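\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{question}[theo]{Question}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newtheorem{remark}[theo]{Remark}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\ws}{\mathsf{WP}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\supp}{supp}

\title{\bfseries Multiple Polynomial Recurrence in Nilsystems}
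\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that measurable and topological multiple recurrence coincide in every individual nilsystem, for arbitrary patterns. This extends a theorem of Hern\'andez on polynomial patterns in the class of Weyl systems. His description of recurrence through Kronecker systems extends to nilsystems exactly when the polynomials are linearly independent. For recurrence with positive density along $r$ polynomials, we show that $r$-step nilsystems decide the matter for all ergodic systems. This rests on a proof of the conjecture of Bergelson, Leibman, and Lesigne that $r$ polynomials have complexity at most $r$. We also show that the Host--Kra and Weyl complexities can differ, and we prove Hern\'andez's three conjectures on Weyl polynomials.
\end{abstract}

\section{Introduction}

The multiple recurrence theorems of Furstenberg \cite{Fur} and of Bergelson and Leibman \cite{BL} say that a set of positive measure returns to itself along any polynomial pattern without constant terms. One would like to know to which sets of integers the return time can be confined.

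Throughout, a \emph{family} is a set $P=\{p_1,\dots,p_r\}$ of distinct nonzero integer-valued polynomials vanishing at $0$, and $p_0=0$. A set $R\subseteq\N$ is a set of \emph{$P$-measurable recurrence} for a measure-preserving system $(X,\mu,T)$ if, whenever $\mu(A)>0$, infinitely many $n\in R$ satisfy $\mu(\bigcap_{j=0}^rT^{-p_j(n)}A)>0$. It is a set of \emph{$P$-topological recurrence} for a minimal system $(X,T)$ if, for every nonempty open $U$, it has infinite intersection with
\[
N_P(U)=\Big\{n\in\N:\bigcap_{j=0}^rT^{-p_j(n)}U\neq\emptyset\Big\}.
\]
K\v{r}\'{\i}\v{z} \cite{Kri} showed that these notions differ in general, already for $P=\{n\}$.

Hern\'andez \cite{Her} studied them in Weyl systems, the ergodic unipotent affine maps of compact abelian Lie groups. He attached to $P$ a space $\ws(P)$ of \emph{Weyl polynomials}. His main theorem states that three properties of $R$ are equivalent: $P$-measurable recurrence for all Weyl systems, $P$-topological recurrence for all Weyl systems, and recurrence along a basis of $\ws(P)$ for all Kronecker systems. He also showed that it suffices to test Weyl systems of step $W(P)$, the Weyl complexity of $P$.

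Weyl systems are special nilsystems, and it is the whole class of nilsystems that governs polynomial ergodic averages. In that class, Host, Kra, and Maass \cite{HKM} reduced $\{n\}$-recurrence to Kronecker systems, and Huang, Shao, and Ye \cite{HSY} described topological $\{n,\dots,rn\}$-recurrence in $r$-step nilsystems. This suggests the following question.

\begin{question}\label{q1}
Let $P$ be a family.
\begin{enumerate}[{\bf (i)}]
\item Do $P$-measurable and $P$-topological recurrence coincide in nilsystems?
\item Can $P$-recurrence be tested on Kronecker systems, or on nilsystems of bounded step?
\end{enumerate}
\end{question}

The proof in \cite{Her} approximates a correlation sequence by an explicit sum for all large $n$. In nilsystems the analogous error term is small in density but need not tend to zero (see Shalom \cite{Sha}), and $R$ may lie where it is large. Our main result avoids such approximations. It answers (i) one system at a time, with a uniform lower bound, and with no assumption on the pattern.

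\begin{thmx}\label{A}
Let $X=G/\Gamma$ be a compact nilmanifold with Haar measure $\mu$, let $r\in\N$, and let $A\subseteq X$ have positive measure. There are a nonempty open set $U\subseteq X$ and $c>0$ such that, for all $g_0,\dots,g_r\in G$,
\[
\bigcap_{j=0}^r g_j^{-1}U\neq\emptyset\quad\Longrightarrow\quad\mu\Big(\bigcap_{j=0}^r g_j^{-1}A\Big)\geq c.
\]
In particular, for each nilsystem and each family $P$, the sets of $P$-measurable recurrence and the sets of $P$-topological recurrence for that system are the same.
\end{thmx}

We may therefore speak of $P$-recurrence for a nilsystem. The next theorem determines when the description through Kronecker systems survives.

\begin{thmx}\label{B}
Let $P$ be a family.
\begin{enumerate}
\item If $P$ is linearly independent, a set is a set of $P$-recurrence for a nilsystem if and only if it is one for the Kronecker factor of that nilsystem.
\item If $P$ is linearly dependent, there is a set which is a set of $Q$-recurrence for all Kronecker systems and all families $Q$, but is not a set of $P$-recurrence for some nilsystem.
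\end{enumerate}
\end{thmx}

Hern\'andez's bound on the step does not extend either, even if $W(P)$ is replaced by an arbitrary function of $W(P)$.

\begin{thmx}\label{C}
For every $s\geq2$ there are a family $P$ with $W(P)=2$ and a set of $P$-recurrence for all $s$-step nilsystems which is not a set of $P$-recurrence for all nilsystems.
\end{thmx}

If return times of zero density are disregarded, there is a three-way equivalence that holds for every family and for all ergodic systems. We write $\overline d$ for upper density.

\begin{thmx}\label{D}
Let $P$ be a family of $r$ polynomials and let $R\subseteq\N$. The following are equivalent.
\begin{enumerate}
\item For every ergodic system and every set $A$ of positive measure,
\[
\limsup_{N\to\infty}\frac1N\sum_{n\in R,\ n\leq N}\mu\Big(\bigcap_{j=0}^rT^{-p_j(n)}A\Big)>0.
\]
\item For every minimal system and every nonempty open set $U$, $\overline d(R\cap N_P(U))>0$.
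\item For every $r$-step nilsystem and every nonempty open set $U$, $\overline d(R\cap N_P(U))>0$.
\end{enumerate}
\end{thmx}

The step $r$ cannot be lowered in general (Remark~\ref{sharp}). Without densities, (2) does not imply (1) by \cite{Kri}, and (3) does not imply (2) by an example of Alweiss \cite{Alw}. Related comparisons between a minimal system and its nilfactors appear in \cite{GKL,Kou}.

The value $r$ comes from a bound on the Host--Kra complexity $HK(P)$. This is the least $k$ for which the Host--Kra factor $Z_{k-1}$ is characteristic for $P$ in all totally ergodic systems.

\begin{thmx}\label{E}
Let $P$ be a family of $r$ polynomials.
\begin{enumerate}
\item We have $W(P)\leq HK(P)\leq r$. If $r\geq2$, then $Z_{r-1}$ is characteristic for $P$ in every ergodic system.
\item For $P=\{n,\,2n,\,3n,\,4n,\,n^3-n^2,\,n^3,\,n^3+n^2-n\}$ we have $W(P)=4<HK(P)$.
\end{enumerate}
\end{thmx}

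The bound $W(P)\leq r$ was conjectured by Bergelson, Leibman, and Lesigne \cite{BLL}, and it is attained by linear families. The complexity of three polynomials was determined by Frantzikinakis \cite{Fra}. Part (2) disproves the conjectured equality $HK=W$, which Kuca \cite{Kuc} proved for families with only homogeneous relations; see also \cite[Problem 33]{Kuc2}.

Finally, the Weyl polynomials retain their meaning in arbitrary systems. A \emph{$P$-correlation sequence} is a sequence $n\mapsto\int\prod_{j=0}^rT^{p_j(n)}f_j\,d\mu$ with $f_j\in L^\infty(\mu)$. We write $\M(a)=\lim_N\frac1N\sum_{n=1}^Na(n)$.

\begin{thmx}\label{F}
Let $P$ and $Q$ be families with $\ws(P)\cap\ws(Q)=\{0\}$. Let $a$ be a $P$-correlation sequence of any system, and let $b$ be a $Q$-correlation sequence of a totally ergodic system. Then $\M(ab)=\M(a)\M(b)$.
\end{thmx}

This settles Conjectures 3.21, 3.22 and 4.15 of \cite{Her} and answers its Question 1.1(ii); see Corollary~\ref{conj}. One part of Question~\ref{q1}(ii) remains open: we do not know whether $r$-step nilsystems suffice to test $P$-recurrence in all nilsystems when no density is required (Question~\ref{open}).

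Section~\ref{s2} collects the results that we quote. In Section~\ref{s3} we bound the degree of algebraic relations in a polynomial pattern, describe the orbit of the diagonal of a nilsystem, and deduce Theorems~\ref{E} and~\ref{F}. Section~\ref{s4} contains the proofs of Theorems~\ref{A}--\ref{D}.

\subsection{Notation}
We put $e(x)=e^{2\pi ix}$ and $Tf=f\circ T$. For $x\in\R^d$, $|x|$ is the maximum norm, $[x]$ is a nearest integer vector, and $\|x\|=|x-[x]|$. The order of vanishing of a power series at $0$ is denoted by $\ord$.

\section{Preliminaries}\label{s2}

\subsection{Basic notions}
Systems are invertible and act on standard probability spaces. A \emph{nilsystem} is an ergodic translation $Tx=\tau x$ of a compact nilmanifold $X=G/\Gamma$. We use the following facts from \cite[Chapters 10 and 11]{HKbook}.

A nilsystem is minimal and uniquely ergodic, and it is totally ergodic if and only if it is connected. Every orbit closure of a translation of a nilmanifold is a nilsystem. Conversely, every $s$-step nilsystem is such an orbit closure in an $s$-step nilmanifold whose group is connected and simply connected.

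Unless stated otherwise, we present a nilsystem so that the identity component $G^0$ is simply connected and $G$ is generated by $G^0$ and $\tau$. Let $\g$ be the Lie algebra of $G^0$, with the rational structure given by $\Gamma^0=\Gamma\cap G^0$. The terms $G_k$ of the lower central series are connected for $k\geq2$. Their Lie algebras are rational and satisfy
\begin{equation}\label{lcs}
\g_1=\g,\qquad\g_{k+1}=[\g,\g_k]+(\Ad\tau-1)\g_k.
\end{equation}
If $X$ has $\ell$ components, each of them is a connected nilsystem under $T^\ell$, with the same groups $G_k$ for $k\geq2$.

Suppose that $X$ is connected, so that $X=G^0/\Gamma^0$ and $\tau=a\gamma$ with $a\in G^0$ and $\gamma\in\Gamma$. Then $D=\log\Ad\gamma$ is a rational nilpotent derivation of $\g$. Form the nilpotent Lie algebra $\hat\g=\g\oplus\R\delta$ with $[\delta,u]=Du$, its simply connected group $\hat G$, and the lattice $\hat\Gamma=\Gamma^0\exp(\Z\delta)$. Writing $a\exp\delta=\exp\zeta$ with $\zeta\in\delta+\g$, we get
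\begin{equation}\label{model}
T^m(x\Gamma^0)=\exp(m\zeta)\,x\exp(-m\delta)\,\Gamma^0\qquad(x\in G^0).
\end{equation}
The flow $\exp(t\zeta)$ on $\hat G/\hat\Gamma$ is the suspension of $T$, and so it is minimal. Here \eqref{lcs} reads $\g_{k+1}=[\g,\g_k]+D\g_k$. Hence $\g_k$ is spanned by the brackets
\begin{equation}\label{brackets}
[D^{a_1}u_1,[D^{a_2}u_2,\dots,D^{a_l}u_l]\dots],\qquad u_i\in\g,\quad\sum_{i=1}^l(a_i+1)\geq k.
\end{equation}

Let $H$ be a connected, simply connected nilpotent Lie group with a lattice $\Lambda$. A map $\Phi:\Z^d\to H$ is \emph{polynomial} if $\log\Phi$ is. A \emph{horizontal form} is a rational linear form on the Lie algebra $\h$ that vanishes on $[\h,\h]$. \emph{Well distributed} means equidistributed along every F\o lner sequence.

\begin{theo}[Leibman \cite{Lei1,Lei2}]\label{leibman}
Let $\Phi:\Z^d\to H$ be polynomial, with $\Phi(0)$ equal to the identity.
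\begin{enumerate}
\item If $\eta(\log\Phi)$ has an irrational coefficient for every nonzero horizontal form $\eta$, then $\Phi\Lambda$ is well distributed in $H/\Lambda$.
\item If $d=1$, there are $M\in\N$ and a connected closed subgroup $H'$ such that $H'\Lambda/\Lambda$ is closed and $\Phi(Mn)\Lambda$ is well distributed in it.
\end{enumerate}
\end{theo}

The main tool for Theorem~\ref{A} is the following special case of a theorem on limits of unipotent-invariant measures.

\begin{theo}[{Mozes and Shah \cite[Theorem 1.1]{MS}}]\label{ms}
Let $G$ be a connected nilpotent Lie group with a lattice $\Gamma$. Let $\lambda_k$ be probability measures on $G/\Gamma$, each invariant and ergodic under some one-parameter subgroup, and suppose that $\lambda_k\to\lambda$ weakly. Then $\supp\lambda$ is a single orbit of the group $\{g\in G:g\lambda=\lambda\}$. Moreover, there are $h_k\in G$ tending to the identity such that $\supp\lambda_k\subseteq h_k\supp\lambda$ for all large $k$.
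\end{theo}

We need two more facts about polynomial sequences $g:\Z\to H$ adapted to a fixed rational filtration of degree less than $k$. First, they form a compact set modulo $\Lambda$-valued sequences \cite[Appendix C]{GTZ2}. Thus any sequence of them has a subsequence $g_i$ with $g_i(h)\Lambda\to g(h)\Lambda$ for all $h\in\Z$, where $g$ is again adapted to the filtration. Second, for Lipschitz $F$, the sequence $F(g(h)\Lambda)$ is asymptotically orthogonal to every bounded sequence whose Gowers $U^k[N]$ norms tend to zero \cite[Appendix G]{GTZ1}.

\begin{lemma}\label{degree}
Let $g$ be adapted to a filtration of degree less than $k$, with $g(0)\in\Lambda$. If $V$ is a neighborhood of the identity coset and $\theta$ is irrational, then $\{h\in\N:g(h)\Lambda\in V,\ \|h^k\theta\|>1/4\}$ has positive lower density.
\end{lemma}
\begin{proof}
Take a Lipschitz $F\geq0$ that is supported in $V$ and positive at the identity coset. By Theorem~\ref{leibman}(2), the averages of $F(g(h)\Lambda)$ have positive lower limit. For $l\neq0$, the $U^k[N]$ norms of $e(lh^k\theta)$ tend to zero. Approximation by trigonometric polynomials now shows that $F(g(h)\Lambda)\big(1_{\|h^k\theta\|>1/4}-\tfrac12\big)$ has mean zero.
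\end{proof}

\subsection{Characteristic factors and complexities}
The Host--Kra factor $Z_k$ of an ergodic system is its largest factor that is an inverse limit of $k$-step nilsystems. The factor $Z_0$ is trivial, and for a nilsystem and $k\geq1$ we have $Z_k=G/G_{k+1}\Gamma$ \cite{HKbook}.

A factor $Y$ is \emph{characteristic} for $P$ if the averages $\frac1N\sum_{n\leq N}\prod_{j=1}^rT^{p_j(n)}f_j$ tend to $0$ in $L^2$ whenever some $\E(f_j\mid Y)$ vanishes. The complexities $HK(P)$ and $W(P)$ are the least $k$ such that $Z_{k-1}$ is characteristic in all totally ergodic systems and in all connected Weyl systems, respectively. Clearly $W(P)\leq HK(P)$.

\begin{theo}[Host and Kra \cite{HK}, Leibman \cite{Lei3}]\label{hkl}
These averages converge in $L^2$. For each family $P$ there is $k$ such that $Z_k$ is characteristic for $P$ in every ergodic system.
\end{theo}

The next lemma is the argument of \cite[Section 4]{BHK}.

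\begin{lemma}\label{null}
Suppose that $Z_k$ is characteristic for $P$ in every ergodic system. Let $c$ be a $P$-correlation sequence of an ergodic system, and let $\tilde c$ be obtained by replacing each $f_j$ with $\E(f_j\mid Z_{k+1})$. Then $\M(|c-\tilde c|)=0$.
\end{lemma}
\begin{proof}
Suppose that $\E(f_j\mid Z_{k+1})=0$ for some $j\geq1$. Then $f_j\otimes\bar f_j$ is orthogonal to the factor $Z_k$ of almost every ergodic component of $\mu\times\mu$ \cite[Section 4]{BHK}, so $\M(|c|^2)=0$. We may therefore replace $f_1,\dots,f_r$ one at a time. Replacing $f_0$ afterwards changes nothing.
\end{proof}

\begin{remark}\label{components}
Let $c$ be a $P$-correlation sequence of a nilsystem with $\ell$ components. If $M$ is sufficiently divisible, then $P_i=\{(p_j(Mn+i)-p_j(i))/\ell:1\leq j\leq r\}$ is a family for each $0\leq i<M$. The sequence $c(Mn+i)$ is then the average, over the components, of the $P_i$-correlation sequences of $T^\ell$ formed with the functions $T^{p_j(i)}f_j$.
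\end{remark}

\section{Weyl polynomials and complexity}\label{s3}

\subsection{Relations and their degrees}

\begin{defn}
The space $\ws(P)$ consists of those $q\in\R[y]$ with $q(0)=0$ for which there are real polynomials $f_0,\dots,f_r$ with
\begin{equation}\label{relation}
\sum_{j=0}^rf_j(x+p_j(y))=q(y).
\end{equation}
A \emph{relation} is an identity \eqref{relation} with $q=0$. Its \emph{degree} is $\max_j\deg f_j$.
\end{defn}

Expanding the $f_j$ in the basis $\binom xi$ and using Vandermonde's identity turns this into the matrix definition in \cite[Section 3]{Her}. In the same way, \cite[Proposition 4.1]{BLL} says that $W(P)-1$ is the largest degree of a relation. Since \eqref{relation} is a linear system with rational coefficients, $\ws(P)$ has a basis in $\Q[y]$.

To bound the degree of a relation, we group the polynomials by their leading terms and rescale. Let $d\geq1$, and let $F(t)=\sum_aC_a(y)t^a$ be a nonzero power series with $C_a\in\R[y]$ and $\deg C_a\leq da$. Put
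\[
\rho_d(F)=\min\Big\{a-\frac{\deg C_a}{d}:C_a\neq0\Big\},\qquad
\ini_dF(s)=\lim_{y\to\infty}y^{d\rho_d(F)}F(s/y^d),
\]
where the limit is taken coefficientwise. The exponents occurring in $\ini_dF$ are exactly the $a$ that attain the minimum. In particular, $\ord F\leq\ord\ini_dF$.

\begin{lemma}\label{order}
Let $q_1,\dots,q_k$ be distinct real polynomials of degree at most $d$ that vanish at $0$. Let $\varphi_1,\dots,\varphi_k\in\R[[t]]$ be nonzero, and let $v=\min_j\ord\varphi_j$. Then $F=\sum_j\varphi_j(t)e^{tq_j(y)}$ is nonzero, and $\ord\ini_dF\leq v+k-1$.
\end{lemma}
\begin{proof}
We induct on $d$. Group the $q_j$ according to their coefficient $\lambda$ of $y^d$, and write
\[
F=\sum_\lambda e^{\lambda y^dt}F_\lambda,\qquad F_\lambda=\sum_{j\in J_\lambda}\varphi_j(t)e^{t(q_j(y)-\lambda y^d)}.
\]
Put $k_\lambda=|J_\lambda|$ and $v_\lambda=\min_{j\in J_\lambda}\ord\varphi_j$. We claim that $F_\lambda\neq0$ and that, with $\rho_\lambda=\rho_d(F_\lambda)$, every exponent $a$ occurring in $Q_\lambda=\ini_dF_\lambda$ satisfies
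\begin{equation}\label{window}
v_\lambda\leq\rho_\lambda\leq a\leq v_\lambda+k_\lambda-1.
\end{equation}
If $d=1$, then $F_\lambda$ is a single $\varphi_j$ and the claim is clear. Let $d\geq2$, and let $C_a$ be the coefficients of $F_\lambda$. They vanish for $a<v_\lambda$, and otherwise $\deg C_a\leq d(a-v_\lambda)$. This gives the first inequality. The second holds because $\deg C_a\geq0$. By induction, $F_\lambda\neq0$ and the quantity $(d-1)a-\deg C_a$ is minimized at some $a_0\leq v_\lambda+k_\lambda-1$. Then $da-\deg C_a>da_0-\deg C_{a_0}$ for all $a>a_0$, which gives the third inequality.

Let $\rho=\min_\lambda\rho_\lambda$, $b=\lceil\rho\rceil$ and $S=\{\lambda:\rho_\lambda=\rho\}$. As $y\to\infty$, the series $y^{d\rho}F(s/y^d)$ tends to $\sum_{\lambda\in S}Q_\lambda(s)e^{\lambda s}$. The $Q_\lambda$ are nonzero polynomials, so this limit is nonzero, and it equals $\ini_dF$.

By \eqref{window}, for $\lambda\in S$ the quotient $Q_\lambda/s^b$ is a polynomial of degree less than $v_\lambda+k_\lambda-b$. Hence $s^{-b}\ini_dF$ solves a linear differential equation with constant coefficients of order $\sum_{\lambda\in S}(v_\lambda+k_\lambda-b)$. A nonzero solution cannot vanish to that order, so
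\[
\ord\ini_dF\leq b-1+\sum_{\lambda\in S}(v_\lambda+k_\lambda-b).
\]
Choose $\lambda_0$ with $v_{\lambda_0}=v$. By \eqref{window} we have $b\leq v+k_{\lambda_0}-1$, so the term of index $\lambda_0$ is positive and may be added to the sum if it is absent. For every other $\lambda\in S$ we have $v_\lambda\leq\rho\leq b$, so its term is at most $k_\lambda$. The total is at most $v+k-1$.
\end{proof}

\begin{cor}\label{bound}
Let $k\geq1$, and let $q_0,\dots,q_k$ be distinct real polynomials vanishing at $0$. If $f_0,\dots,f_k$ are polynomials and $\sum_jf_j(x+q_j(y))$ is constant, then $\deg f_j\leq k-1$ for all $j$.
\end{cor}
\begin{proof}
We may assume that the constant is $0$ and that $m=\max_j\deg f_j\geq1$. Write $f_j=\varphi_j(\partial_x)x^m$ with polynomials $\varphi_j$, at least one of which has order $0$. With $F=\sum_j\varphi_j(t)e^{tq_j(y)}$, the hypothesis says that $F(\partial_x)x^m=0$, that is, $\ord F\geq m+1$. Lemma~\ref{order}, applied to the nonzero $\varphi_j$, gives $\ord F\leq k$.
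\end{proof}

This already proves $W(P)\leq r$.

\subsection{The orbit of the diagonal}
Let $X$ be a connected nilsystem, written as in \eqref{model}. Let $\mathfrak m\subseteq\g^{r+1}$ be the linear span of the vectors
\begin{equation}\label{gens}
\big(e^{p_j(y)D}u\big)_{j=0}^r\quad\text{and}\quad\big(p_j'(y)e^{p_j(y)D}u\big)_{j=0}^r\qquad(u\in\g,\ y\in\R),
\end{equation}
and let $\h$ be the Lie algebra generated by $\mathfrak m$. It is rational and contains the diagonal. Put $H=\exp\h$, and let $m_H$ be the Haar measure of the orbit of the identity coset under $H$ in $X^{r+1}$.

Orbits of the diagonal were studied by Leibman \cite{Lei4}. Their connectedness, and the fact that \eqref{limit} below does not depend on the progression, are due to Ouyang, Qiu, and Ye \cite{OQY}, who also use the suspension and logarithmic derivatives. We need the explicit generators \eqref{gens} and the following formula for the frequencies.

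\begin{prop}\label{orbit}
There are $x\in G^0$, a polynomial map $\Phi:\Z^2\to H$, and real numbers $\beta_\nu$ that are rationally independent together with $1$, with the following properties.
\begin{enumerate}
\item The point $(T^{m+p_j(n)}x\Gamma^0)_{j=0}^r$ is the coset of $(x,\dots,x)\Phi(m,n)$.
\item For each nonzero horizontal form $\eta$ on $\h$ there are $f_{j,\nu}\in t\Q[t]$ such that
\[
\eta(\log\Phi(m,n))=\sum_\nu\beta_\nu w_\nu(m,n),\qquad w_\nu(m,n)=\sum_{j=0}^rf_{j,\nu}(m+p_j(n)),
\]
and the $w_\nu$ are not all zero.
\end{enumerate}
Consequently, for the $P$-correlation sequence $c$ of $f_0,\dots,f_r$ and all $M\in\N$, $i\in\Z$,
\begin{equation}\label{limit}
\lim_{N\to\infty}\frac1N\sum_{n=1}^Nc(Mn+i)=\int f_0\otimes\dots\otimes f_r\,dm_H.
\end{equation}
\end{prop}
\begin{proof}
Let $\mathfrak s$ be the smallest rational subspace of $\hat\g$ containing $\Ad(G^0)\zeta$. It is invariant under $\Ad\Gamma^0$, and hence under $\Ad G^0$ by Zariski density. Thus $[\g,\mathfrak s]\subseteq\mathfrak s$. Since $\mathfrak s=\R\zeta+(\mathfrak s\cap\g)$, it is a subalgebra. The closed set $\exp(\mathfrak s)\hat\Gamma/\hat\Gamma$ contains an orbit of the minimal flow $\exp(t\zeta)$, so $\mathfrak s=\hat\g$.

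It follows that for almost every $x\in G^0$, no nonzero rational form vanishes at $\Ad(x^{-1})\zeta$. Fix such an $x$ and a rational basis $(u_\nu)$ of $\g$. Write $\Ad(x^{-1})\zeta=\delta+\xi$ with $\xi=\sum_\nu\beta_\nu u_\nu$. Then $1$ and the $\beta_\nu$ are rationally independent.

For real $t,m,n$, put $g(t)=\exp(t(\delta+\xi))\exp(-t\delta)$ and $\Phi(m,n)=(g(m+p_j(n)))_{j=0}^r$. Property (1) follows from \eqref{model}. We have $g(t)^{-1}g'(t)=e^{tD}\xi$. So $\Phi^{-1}\partial_m\Phi$ and $\Phi^{-1}\partial_n\Phi$ are the vectors \eqref{gens} with $y=n$ and $u=e^{mD}\xi$. As $\Phi(0,0)$ is the identity, $\Phi$ takes values in $H$.

Extend $\eta$ to a rational form $(\eta_0,\dots,\eta_r)$ on $\g^{r+1}$. Since $\eta\circ\log$ is a homomorphism on $H$, the differential of $\eta(\log\Phi)$ is $\eta(\Phi^{-1}d\Phi)$. Integrating gives the formula in (2), with $f_{j,\nu}(t)=\int_0^t\eta_j(e^{sD}u_\nu)\,ds$. If all $w_\nu$ vanished, their partial derivatives at $m=0$ would show that $\eta$ vanishes on $\mathfrak m$, and hence on $\h$.

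For \eqref{limit} we may take the $f_j$ continuous. By unique ergodicity, $c(n)$ is the mean over $m$ of $\prod_jf_j(T^{m+p_j(n)}x\Gamma^0)$. By (2) and Theorem~\ref{leibman}, $\Phi(m,Mn+i)$ is well distributed for $m_H$. Since $(x,\dots,x)\in H$, this gives \eqref{limit}.
\end{proof}

\subsection{The Host--Kra complexity}
We pass from Corollary~\ref{bound} to nilsystems by splitting $P$ into subfamilies and taking commutators. Liu \cite{Liu} uses this device with two linearly independent subfamilies.

\begin{lemma}\label{contain}
We have $(\g_r)^{r+1}\subseteq\h$.
\end{lemma}
\begin{proof}
Fix $j$. Let $I\subseteq\{0,\dots,r\}\setminus\{j\}$, let $a\geq0$ satisfy $|I|\leq a+1$, and let $u\in\g$. We claim that some vector of $\mathfrak m$ has $j$-th coordinate $D^au$ and vanishes at the coordinates in $I$.

If $I$ is empty, a diagonal vector will do. Otherwise, let $(\eta_i)_{i\in I\cup\{j\}}$ be any linear form annihilating the projection of $\mathfrak m$ to these coordinates, and put $f_i(t)=\int_0^t\eta_i(e^{sD}u)\,ds$. By \eqref{gens}, both partial derivatives of $\sum_if_i(x+p_i(y))$ vanish. Corollary~\ref{bound} gives $\deg f_j\leq|I|-1\leq a$, so $\eta_j(D^au)=f_j^{(a+1)}(0)=0$. The claim follows by duality.

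Now let $w$ be a bracket \eqref{brackets} with $k=r$. Partition $\{0,\dots,r\}\setminus\{j\}$ into possibly empty sets $I_1,\dots,I_l$ with $|I_i|\leq a_i+1$, and apply the claim to each triple $(I_i,a_i,u_i)$. The bracket of the resulting vectors lies in $\h$. It equals $w$ at coordinate $j$ and vanishes elsewhere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{E}(1)]
Let $X$ be ergodic, and totally ergodic if $r=1$. Suppose that $\E(f_j\mid Z_{r-1})=0$ for some $j\geq1$. The averages converge in $L^2$, so it suffices to show that the correlation sequence $c$ has mean zero for every $f_0$.

By Theorem~\ref{hkl} and martingale convergence, we may replace the functions by their conditional expectations on a nilsystem factor. By Remark~\ref{components}, we may assume that this nilsystem is connected. Both reductions preserve the hypothesis, which now says that $f_j$ has integral zero on almost every orbit of $\exp\g_r$. By Lemma~\ref{contain}, $m_H$ is invariant under $\exp\g_r$ acting on the $j$-th coordinate. So the integral in \eqref{limit} vanishes.
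\end{proof}

\begin{proof}[Proof of Theorem~\ref{E}(2)]
Number the polynomials in the order listed, and put $(a_5,a_6,a_7)=(1,-2,1)$. A direct computation gives
\begin{equation}\label{three}
\sum_{j\geq5}a_jp_j(y)=-y,\qquad\sum_{j\geq5}a_jp_j(y_1)p_j(y_2)=-y_1y_2\big((y_1-y_2)^2+y_1+y_2-1\big).
\end{equation}

\emph{The Weyl complexity.} The fourth difference of $x^3$ is a relation of degree $3$. If there were a relation of larger degree, differentiating in $x$ would give one of degree $4$. Consider a relation of degree at most $4$. Let $m=\max_{j\geq5}\deg f_j$, and let $b_j$ be the coefficient of $x^m$ in $f_j$.

If $m\geq3$, differentiate in $x$ until $m=3$, and put $x=0$. The coefficients of $y^9,y^8,y^7$ give $b_5+b_6+b_7=0$, $b_5=b_7$ and $b_5=0$, which is impossible. If $m=2$, the coefficients of $y^6$ and $y^5$ show that $(b_5,b_6,b_7)$ is proportional to $(a_5,a_6,a_7)$. By \eqref{three}, whenever $m\leq2$ the sum $\sum_{j\geq5}f_j(x+p_j(y))$ therefore has total degree at most $3$. The five forms $(x+jy)^4$, $0\leq j\leq4$, are linearly independent, so no $f_j$ has degree $4$. Thus $W(P)=4$.

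\emph{A relation in two variables.} We claim that there are polynomials $F_j(x_1,x_2)$ of degree at most $4$, with $F_4=x_1x_2(x_1-x_2)^2/24$, such that
\begin{equation}\label{birel}
\sum_{j=0}^7F_j\big(x_1+p_j(y_1),\,x_2+p_j(y_2)\big)=0.
\end{equation}
Take $F_j=a_jx_1x_2$ for $j\geq5$. By \eqref{three}, these three terms add up to
\[
x_1x_2-(x_1+y_1)(x_2+y_2)-y_1y_2(y_1-y_2)^2+(\text{a cubic polynomial in }y_1,y_2).
\]
The first two summands are cancelled by terms of $F_0$ and $F_1$. The others are cancelled by means of the identity $k!\,B(\mathbf y)=\sum_{j=0}^k(-1)^{k-j}\binom kjB(\mathbf x+j\mathbf y)$, valid for forms $B$ of degree $k$. This proves the claim.

\emph{The nilsystem.} Let $\mathcal R=\R[t_1,t_2]/(t_1,t_2)^3$ and $\g=\mathcal Re_1\oplus\mathcal Re_2\oplus\mathcal Re_3$, with the $\mathcal R$-bilinear bracket for which $[e_1,e_2]=e_3$ and $e_3$ is central. Let $D$ multiply the three summands by $t_1$, $t_2$ and $t_1+t_2$. Let $\hat\Gamma$ be the lattice generated by $\exp\delta$ and the exponentials of the monomial basis of $\g$. Take $\zeta=\delta+\xi$, where $1$ and the coordinates of $\xi$ are rationally independent. By Theorem~\ref{leibman}, the map \eqref{model} is then a connected nilsystem.

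The $e_3$-component of $\h$ is spanned by the vectors $(\varphi\,\epsilon_j\,e^{t_1p_j(y_1)+t_2p_j(y_2)})_j$. Here $\varphi\in\mathcal R$, and $\epsilon_j$ is one of the four expressions $1$, $p_j'(y_1)$, $p_j'(y_2)$, $p_j'(y_1)p_j'(y_2)$. Consider the linear form on $\mathcal R^8$ given by
\[
(\varphi_j)_j\longmapsto\sum_j\big(\varphi_j(\partial_1,\partial_2)\,\partial_1\partial_2F_j\big)(0).
\]
It is well defined because $\deg F_j\leq4$. Its value at each of the vectors above is a derivative of the left side of \eqref{birel}, and so is zero. On the other hand, $\g_4\supseteq(t_1,t_2)^2e_3$, and $\partial_1\partial_2F_4$ has degree $2$. Hence $\h$ does not contain the copy of $\g_4$ in the coordinate $j=4$.

So $m_H$ is not invariant under some $g\in G_4$ acting on that coordinate. By \eqref{limit}, some correlation sequence with $f_4$ of the form $f-f\circ g$ has nonzero mean. Since $\E(f_4\mid Z_3)=0$, the factor $Z_3$ is not characteristic.
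\end{proof}

\subsection{Polynomial multicorrelation sequences in general systems}

\begin{proof}[Proof of Theorem~\ref{F}]
By ergodic decomposition and dominated convergence, we may assume that the first system is ergodic. By Theorem~\ref{hkl}, Lemma~\ref{null} and approximation, we may assume that both systems are nilsystems and that all functions are continuous. The second nilsystem is connected.

Pass to the progressions $Mn+i$ of Remark~\ref{components}. By \eqref{limit}, $b(Mn+i)$ has mean $\M(b)$ for every $i$. By \eqref{relation}, the Weyl polynomials of the two new families are the images of $\ws(P)$ and $\ws(Q)$ under the injective map $w\mapsto w(My+i)-w(i)$. So the hypothesis is preserved, and we may assume that both nilsystems are connected.

Apply Proposition~\ref{orbit} to both, marking the objects of the second with primes. The product $a(n)b(n)$ is the mean over $(m,m')$ of a continuous product function of $(\Phi(m,n),\Phi'(m',n))$. It therefore suffices to show that this map is well distributed for $m_H\times m_{H'}$. If it is not, Theorem~\ref{leibman} gives horizontal forms $\eta,\eta'$, not both zero, for which
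\[
\sum_\nu\beta_\nu w_\nu(m,n)+\sum_\nu\beta'_\nu w'_\nu(m',n)\in\Q[m,m',n].
\]
Monomials containing $m$ occur only in the first sum. As $1$ and the $\beta_\nu$ are rationally independent, no $w_\nu$ depends on $m$. Hence $w_\nu\in\ws(P)$, and likewise $w'_\nu\in\ws(Q)$. The displayed polynomial is thus a rational element of the direct sum $\ws(P)\oplus\ws(Q)$ of rational subspaces, so each of the two sums is rational. This forces all $w_\nu$ and $w'_\nu$ to vanish, contradicting Proposition~\ref{orbit}(2).
\end{proof}

The converse of Theorem~\ref{F} follows from \cite[Corollary D]{Her}, so \cite[Conjecture 3.22]{Her} holds. The other two conjectures are the two parts of the next statement.

\begin{cor}\label{conj}
Let $P$ and $Q$ be families.
\begin{enumerate}
\item Let $h\notin\ws(P)$ be an integer-valued polynomial with $h(0)=0$, let $\alpha$ be irrational, and let $g$ be Riemann integrable on $\T$. For every $P$-correlation sequence $a$ of any system, $g(h(n)\alpha)\,a(n)$ has mean $\M(a)\int g$.
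\item If $\ws(Q)\not\subseteq\ws(P)$, there is a set of $P$-measurable recurrence for all systems which is not a set of $Q$-recurrence for some Weyl system.
\end{enumerate}
\end{cor}
\begin{proof}
The sequence $e(kh(n)\alpha)$ is an $\{h\}$-correlation sequence of an irrational rotation, and $\ws(\{h\})=\R h$. So Theorem~\ref{F} gives (1) for trigonometric polynomials. The general case follows because $h(n)\alpha$ is equidistributed.

For (2) we follow \cite[Proposition 4.16]{Her}. Take an integer-valued $h\in\ws(Q)\setminus\ws(P)$, and put $R=\{n:\|h(n)\alpha\|\geq1/4\}$. By (1) and the polynomial Szemer\'edi theorem \cite{BL}, $R$ is a set of $P$-measurable recurrence. By \cite[Theorem A]{Her}, it is not a set of $Q$-recurrence for all Weyl systems.
\end{proof}

\section{Recurrence in nilsystems}\label{s4}

\subsection{Topological and measurable recurrence}
We study all weak limits of translates of the diagonal, including those that arise only along sparse sequences. We do not need to identify these limits. It is enough that they are homogeneous.

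\begin{proof}[Proof of Theorem~\ref{A}]
Let $x_0$ be a Lebesgue density point of $A$. Let $X_0$ be its connected component, with normalized Haar measure $\mu_0$. We show that a small ball around $x_0$ can serve as $U$. If no ball can, there are $g_{k,j}\in G$ and $x_k\in X$ such that, as $k\to\infty$,
\begin{equation}\label{contra}
g_{k,j}x_k\to x_0\quad(0\leq j\leq r),\qquad\mu\Big(\bigcap_{j=0}^rg_{k,j}^{-1}A\Big)\to0.
\end{equation}
Replacing $g_{k,j}$ by $g_{k,j}g_{k,0}^{-1}$ and $x_k$ by $g_{k,0}x_k$, we may assume that $x_k\to x_0$. Then every $g_{k,j}$ preserves $X_0$ once $k$ is large.

Let $\lambda_k$ be the image of $\mu_0$ under $x\mapsto(g_{k,j}x)_{j=0}^r$. It is a measure on $X_0^{r+1}$, which is a nilmanifold of the connected group $(G^0)^{r+1}$. Choose a one-parameter subgroup $u(t)$ of $G^0$ that is ergodic on $X_0$; by Theorem~\ref{leibman}, a generic one is. Then $\lambda_k$ is invariant and ergodic under the one-parameter subgroup $(g_{k,j}u(t)g_{k,j}^{-1})_j$.

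Pass to a subsequence along which $\lambda_k\to\lambda$. All marginals of $\lambda_k$ and of $\lambda$ equal $\mu_0$. Hence, if $0\leq f\leq1$ is continuous, replacing $1_A^{\otimes(r+1)}$ by $f^{\otimes(r+1)}$ changes its integral against any of these measures by at most $(r+1)\|1_A-f\|_{L^1(\mu_0)}$. Together with \eqref{contra}, this gives
\begin{equation}\label{zero}
\lambda(A^{r+1})=\lim_k\lambda_k(A^{r+1})=0.
\end{equation}

By Theorem~\ref{ms}, $Y=\supp\lambda$ is a compact orbit of the closed group $L$ that preserves $\lambda$. So $Y$ is a smooth submanifold, on which $\lambda$ has a smooth positive density. The points $(g_{k,j}x_k)_j$ lie in $\supp\lambda_k\subseteq h_kY$, and $h_k$ tends to the identity. Therefore $y_0=(x_0,\dots,x_0)$ belongs to $Y$.

Each coordinate projection $\pi_j:Y\to X_0$ is $L$-equivariant, and so has constant rank. It maps $\lambda$ to $\mu_0$, so by Sard's theorem it is a submersion. In suitable charts around $y_0$ and $x_0$ it is thus a linear projection. Density points are preserved by diffeomorphisms, so Fubini's theorem shows that $y_0$ is a density point of $\pi_j^{-1}A$ in $Y$. It is then a density point of $\bigcap_j\pi_j^{-1}A$, which contradicts \eqref{zero}.

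For the last assertion, the choice $g_j=\tau^{p_j(n)}$ shows that topological recurrence implies measurable recurrence. The converse holds because nonempty open sets have positive measure.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}]
A minimal system carries an ergodic measure of full support, so (1) implies (2). Clearly (2) implies (3).

Assume (3), and let $f=\E(1_A\mid Z_r)$. The difference between $\mu(\bigcap_jT^{-p_j(n)}A)$ and $\int\prod_jT^{p_j(n)}f\,d\mu$ tends to zero in density. For $r\geq2$ this follows from Theorem~\ref{E}(1) and Lemma~\ref{null}. For $r=1$ it is the classical consequence of the spectral theorem and Weyl's theorem.

We pass to a nilsystem by the inverse limit argument of Furstenberg and Katznelson \cite{FuKa}. The set $B=\{f>\mu(A)/2\}$ has positive measure. By martingale convergence, there is an $r$-step nilsystem factor $(Y,\nu)$ in which
\[
A'=\Big\{\E(1_B\mid Y)>1-\frac1{2r+2}\Big\}
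\]
has positive measure. On $\bigcap_jT^{-p_j(n)}A'$, the conditional measure of $\bigcap_jT^{-p_j(n)}B$ is at least $1/2$. Hence
\[
\int\prod_{j=0}^rT^{p_j(n)}f\,d\mu\geq\frac12\Big(\frac{\mu(A)}2\Big)^{r+1}\nu\Big(\bigcap_{j=0}^rT^{-p_j(n)}A'\Big).
\]
By Theorem~\ref{A}, there is a nonempty open $U\subseteq Y$ such that the right side is bounded away from zero on $N_P(U)$. Since $\overline d(R\cap N_P(U))>0$, we obtain (1).
\end{proof}

\begin{remark}\label{sharp}
Let $P=\{n,\dots,rn\}$ with $r\geq2$, and let $\alpha$ be irrational. By Lemma~\ref{degree}, the set $\{n:\|n^r\alpha\|>1/4\}$ satisfies (3) for $(r-1)$-step nilsystems. It is not a set of $P$-measurable recurrence \cite{FLW}. So the step in Theorem~\ref{D} is optimal.
\end{remark}

\subsection{Comparison with Kronecker systems}
For linearly independent polynomials, Frantzikinakis and Kra \cite{FK} determined the characteristic factor for averages. We need a statement that holds for all large $n$.

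\begin{prop}\label{decay}
Let $P$ be linearly independent, and let $c$ be a $P$-correlation sequence of a nilsystem. Let $\tilde c$ be obtained by replacing each $f_j$ with $\E(f_j\mid Z_1)$. Then $c(n)-\tilde c(n)\to0$.
\end{prop}
\begin{proof}
Let $G$ be $s$-step with $s\geq2$. By induction on $s$, it suffices to pass from $X$ to $G/G_s\Gamma$. By linearity and approximation, we may assume that each $f_j$ is continuous and satisfies $f_j(zx)=\chi_j(z)f_j(x)$ for $z\in G_s$, where $\chi_j$ is a character of $G_s/(G_s\cap\Gamma)$. We must show that $c(n)\to0$ unless all $\chi_j$ are trivial. If only $\chi_0$ is nontrivial, then $c=0$. So let $\chi_i$ be nontrivial for some $i\geq1$. Write $\chi_j(\exp v)=e(\eta_j(v))$ with $\eta_j$ linear.

We claim that $\eta_i((\Ad\tau-1)u)\neq0$ for some $u\in\g_{s-1}$. Suppose not, and take $u\in\g_{s-1}$ with $\exp u\in\Gamma$. The character $g\mapsto\chi_i([g,\exp u])$ of $G$ is trivial on $\Gamma$ and on $\tau$, and hence trivial by ergodicity. So $\eta_i$ vanishes on $[\g,u]$. Such $u$ span $\g_{s-1}$, and \eqref{lcs} gives $\eta_i=0$, a contradiction.

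Fix $u$ as in the claim, and put $v=(\Ad\tau-1)u$. By linear independence, $\omega(n)=\sum_j\eta_j(v)p_j(n)$ is a nonconstant polynomial. We have $\tau^m\exp(tu)=\exp(tmv)\exp(tu)\tau^m$, so the substitution $x\mapsto\exp(tu)x$ gives
\[
c(n)=e(t\omega(n))\int\prod_jf_j\big(\exp(tu)T^{p_j(n)}x\big)\,d\mu(x)\qquad(t\in\R).
\]
Take $t=1/(2\omega(n))$, which tends to $0$. By uniform continuity, $c(n)=-c(n)+o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}(1)]
Recurrence passes to factors. Conversely, let $Z_1$ be the rotation by $\alpha$, and let $R$ be a set of $P$-recurrence for it. There are $n_k\to\infty$ in $R$ with $p_j(n_k)\alpha\to0$ for all $j$. By Proposition~\ref{decay},
\[
\mu\Big(\bigcap_jT^{-p_j(n_k)}A\Big)\longrightarrow\int\E(1_A\mid Z_1)^{r+1}d\mu\geq\mu(A)^{r+1}.\qedhere
\]
\end{proof}

Both of our remaining counterexamples come from the following construction.

\begin{lemma}\label{susp}
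Let $\alpha\in\R^d$, let $\Theta$ be a real polynomial on $\R^d$ with $\Theta(0)=0$, and let $0<\varepsilon<1/4$. There are a nilsystem and a nonempty open set $U$ with the following property. For every $n\in N_P(U)$ there is $z\in\Z^d$ such that
\[
\|p_j(n)\alpha\|<\varepsilon\quad\text{and}\quad\|\Theta(z+[p_j(n)\alpha])\|<\varepsilon\qquad(0\leq j\leq r).
\]
\end{lemma}
\begin{proof}
Let $G$ consist of the pairs $(f,w)$, where $f$ is a polynomial on $\R^d$ of degree at most $\deg\Theta$ and $w\in\R^d$. With the product $(f,w)(f',w')=(f+f'(\cdot+w),w+w')$, it is a nilpotent Lie group. The pairs with integer coefficients form a lattice $\Gamma$. Let $X$ be the orbit closure of $x_0=(\Theta,0)\Gamma$ under $\tau=(0,\alpha)$. Then
\[
\tau^mx_0=(0,m\alpha-[m\alpha])\,\big(\Theta(\cdot+[m\alpha]),0\big)\,\Gamma.
\]
Let $U$ be the set of points $(0,w)(f,0)\Gamma$ of $X$ with $|w|<\varepsilon/2$ and $\|f(0)\|<\varepsilon$. It is open and contains $x_0$. Each of its points determines $w$, and determines $f(0)$ modulo $1$.

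If $n\in N_P(U)$, the open set $\bigcap_jT^{-p_j(n)}U$ contains some $\tau^mx_0$. Then $\|(m+p_j(n))\alpha\|<\varepsilon/2$ for all $j$, and hence $[(m+p_j(n))\alpha]=[m\alpha]+[p_j(n)\alpha]$. Take $z=[m\alpha]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}(2)]
Take an integer dependence $\sum_{j\geq1}a_jp_j=0$ with minimal support, and put $a_0=-\sum_{j\geq1}a_j$. The symmetric tensor $\sum_ja_jp_j\otimes p_j$ is nonzero. Indeed, if the support consists of $p$ and $\lambda p$, the tensor is a nonzero multiple of $(\lambda^2-\lambda)p\otimes p$, and $\lambda\neq0,1$. If the support is larger, writing one of its members in terms of the others produces nonzero mixed terms. Diagonalizing over $\Q$, we obtain
\[
M\sum_ja_j\,p_j\otimes p_j=\sum_{i=1}^kb_i\,q_i\otimes q_i.
\]
Here $k\geq1$, the numbers $M$ and $b_i$ are nonzero integers, and the $q_i$ are linearly independent elements of the group $\Pi$ generated by $P$.

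Let $\alpha=\sqrt2$ and $\beta=\sqrt3$, and put
\[
R=\Big\{n\in\N:\Big\|\beta\sum_ib_i[q_i(n)\alpha]^2\Big\|>\frac14\Big\}.
\]
If all $\|p_j(n)\alpha\|$ are small enough, the map $p\mapsto[p(n)\alpha]$ agrees on $P\cup\{q_1,\dots,q_k\}$ with a homomorphism $\Pi\to\Z$. In that case $M\sum_ja_j(z+[p_j(n)\alpha])^2=\sum_ib_i[q_i(n)\alpha]^2$ for every $z$. So Lemma~\ref{susp}, with $\Theta(z)=\beta z^2$ and $\varepsilon$ small, gives a nilsystem in which $R\cap N_P(U)=\emptyset$.

Let $\omega:\Z\to\R^l$ be any polynomial map with $\omega(0)=0$. It remains to find arbitrarily large $n\in R$ with $\|\omega(n)\|$ arbitrarily small. Let $\mathbb H=\R^3$ be the Heisenberg group, with product $(x,y,z)(x',y',z')=(x+x',y+y',z+z'+xy')$ and lattice $\Z^3$. Put $g(m)=(2m\alpha\beta,m\alpha,m^2\alpha^2\beta)$. With $y=m\alpha-[m\alpha]$, we have
\begin{equation}\label{heis}
g(m)\Z^3=\big(2m\alpha\beta,\ y,\ \beta y^2-\beta[m\alpha]^2\big)\Z^3.
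\end{equation}
By Theorem~\ref{leibman}(2), along the multiples of some integer the sequence $((g(q_i(n)))_i,\omega(n))$ is well distributed in the orbit of the identity coset under a connected subgroup $H'$ of $\mathbb H^k\times\R^l$. By Theorem~\ref{leibman}(1), its first part is well distributed in $(\mathbb H/\Z^3)^k$. So $H'$ projects onto $\mathbb H^k$, and therefore $H'\supseteq[H',H']=[\mathbb H,\mathbb H]^k\times\{0\}$.

The sequence thus accumulates at the coset of $((0,0,z_i)_i,0)$ for any real $z_i$. Choose them with $\sum_ib_iz_i=1/2$. By \eqref{heis}, the corresponding integers $n$ eventually lie in $R$.
\end{proof}

\subsection{The dependence on the step}
The proof of Theorem~\ref{C} uses the fact that the determinant is affine along directions of rank one. We first construct a rank-one matrix with suitable integer approximations.

\begin{lemma}\label{liouville}
Let $b\geq2$ and $d=b(b+1)+1$. There are a real $b\times b$ matrix $\alpha$, integers $q_i\to\infty$, and integer matrices $\kappa_i,K_i$ such that $\kappa_i$ has rank one and
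\[
q_i^{2b-2}\,|q_i\alpha-\kappa_i|\to0,\qquad|q_i^d\alpha-K_i|\to0,\qquad|\det K_i|\to\infty.
\]
\end{lemma}
\begin{proof}
Index coordinates by $0,\dots,b-1$, and consider $\alpha=uv^T$ with $u_0=v_0=1$. For $\varepsilon>0$, let $\mathcal O_\varepsilon$ be the set of pairs $(u,v)$ for which there are $q,\kappa,K$ as in the statement, with both errors less than $\varepsilon$ and with $q,|\det K|>1/\varepsilon$. This set is open. By Baire's theorem, it suffices to show that it is dense.

Let $u^*,v^*$ be rational, and let $q$ be a large multiple of the square of their common denominator. Put $L=q^b$ and $S=q^d=qL^{b+1}$. Define
\[
x=(0,L,\dots,L^{b-1}),\quad w=(0,L^{-2},\dots,L^{-b}),\quad u=u^*+x/S,\quad v=v^*+w.
\]
Then $(u,v)$ is within $O(L^{-2})$ of $(u^*,v^*)$. The integer matrix $\kappa=qu^*v^{*T}$ has rank one, and $q^{2b-2}|q\alpha-\kappa|=O(1/q)$.

The matrix $S\alpha-xw^T$ has integer entries, and $(xw^T)_{ij}=L^{i-j-1}$ for $i,j\geq1$. So $S\alpha=K+E$, where $K$ is an integer matrix and $|E|\leq1/L$. Row $0$ and column $0$ of $E$ vanish, and its remaining block is triangular with diagonal entries $1/L$. Subtracting $u_i$ times row $0$ of $K$ from row $i$ gives $\det K=S(-1/L)^{b-1}=\pm qL^2$. Thus $(u,v)\in\mathcal O_\varepsilon$ for large $q$.
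\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Let $b=s+1$, let $d$ be as in Lemma~\ref{liouville}, and let $P$ consist of the polynomials
\[
p_{k,\pm}(n)=kn^d\pm n^{2k-1}\qquad(1\leq k\leq b).
\]
They are linearly dependent, so $W(P)\geq2$. Consider a relation of degree at most $2$, with quadratic coefficients $c_0$ and $c_{k,\pm}$. The coefficient of $x$ gives $\sum c_{k,\pm}p_{k,\pm}=0$, and hence $c_{k,+}=c_{k,-}$. All $p_{k,\pm}$ are odd functions, so the even part of the relation at $x=0$ gives $\sum_kc_{k,+}(k^2y^{2d}+y^{4k-2})=0$. Thus all $c_{k,\pm}$ vanish, and then so does $c_0$. Hence $W(P)=2$.

\emph{The set $R$.} Give $p_{k,\pm}$ the weight $a_{k,\pm}=(-1)^{b-k}\binom bk$, and give $p_0$ the weight $a_0=2(-1)^b$. Take $\alpha,q_i,\kappa_i,K_i$ from Lemma~\ref{liouville}. For fixed $h\in\N$ and large $i$,
\[
[p_{k,\pm}(hq_i)\alpha]=kh^dK_i\pm h^{2k-1}q_i^{2k-2}\kappa_i.
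\]
Since $\kappa_i$ has rank one, the terms $\pm\kappa_i$ cancel when the determinants of a pair are added. So for every matrix $z$,
\begin{equation}\label{det}
\sum_ja_j\det\big(z+[p_j(hq_i)\alpha]\big)=2\sum_{k=0}^b(-1)^{b-k}\binom bk\det(z+kh^dK_i)=2\,b!\,h^{bd}\det K_i.
\end{equation}
The integers $\det K_i$ are unbounded, so for almost every $\beta$ the numbers $2\,b!\,\beta\det K_i$ are dense modulo $1$. Fix such a $\beta$, and pass to a subsequence along which they converge modulo $1$ to an irrational $\theta$.

Apply Lemma~\ref{susp} with $\Theta=\beta\det$ and $\varepsilon=1/(8\sum_j|a_j|)$. The set $R=\N\setminus N_P(U)$ is not a set of $P$-recurrence for the resulting nilsystem. By \eqref{det},
\begin{equation}\label{inR}
\|h^{bd}\theta\|>1/4\quad\Longrightarrow\quad hq_i\in R\ \text{ for all large }i.
\end{equation}

\emph{Recurrence in $s$-step nilsystems.} Let $Y$ be an $s$-step nilsystem, realized as an orbit closure of a translation $\sigma$ of $G/\Gamma$, where $G$ is connected, simply connected and $s$-step. Let $V\subseteq G/\Gamma$ be an open set meeting $Y$. After conjugating $\Gamma$, we may assume that the identity coset lies in $V\cap Y$.

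The sequences $g_i(h)=(\sigma^{p(hq_i)})_{p\in P}$ in $G^P$ are adapted to the filtration $((G_{\lceil k/d\rceil})^P)_{k\geq1}$, whose degree is at most $sd<bd$. We now use compactness, as Green \cite{Gre} does in his account of Alweiss's example. Along a subsequence, $g_i(h)\Gamma^P\to g(h)\Gamma^P$ for all $h$, where $g$ is adapted to the same filtration and $g(0)\in\Gamma^P$. Lemma~\ref{degree} gives $h\in\N$ with $g(h)\Gamma^P\in V^P$ and $\|h^{bd}\theta\|>1/4$. By \eqref{inR}, we have $hq_i\in R\cap N_P(V\cap Y)$ for infinitely many $i$.
\end{proof}

The family just constructed has $2s+2$ members, so Theorems~\ref{C} and~\ref{D} leave room for the following.

\begin{question}\label{open}
Let $P$ be a family of $r$ polynomials. Is every set of $P$-recurrence for $r$-step nilsystems a set of $P$-recurrence for all nilsystems?
\end{question}

For $P=\{n,\dots,rn\}$, a positive answer is conjectured in \cite[Section 5]{HKM}. The answer is positive for linearly independent families by Theorem~\ref{B}, and for recurrence with positive density by Theorem~\ref{D}. The analogue for Weyl systems follows from Theorem~\ref{E} and \cite[Theorem B]{Her}. We do not settle the general case.

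\end{document}
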